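\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcF}{\mathcal{F}}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcK}{\mathcal{K}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\Ql}{\QQ_\ell}

\title[Ax--Kochen with finitely many exceptional fields]{An Ax--Kochen theorem with finitely many exceptional fields, via Witt vectors}
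\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each degree $d$, we prove that there is a finite set of $p$-adic fields, all primes $p$ taken together, outside which every rational form of degree $d$ in more than $d^2$ variables has a nontrivial zero. The same holds for systems of forms, and for coefficients in any subfield of bounded ramification. The residue field may be as small as $\FF_2$. It follows that these forms are all everywhere locally soluble over each cyclotomic field of large conductor. The proof rests on a Chevalley--Warning theorem for Witt vectors over $\FF_q((t))$.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with a classical conjecture of Emil Artin.

\begin{conj}[Artin]\label{conj:Artin}
Let $L$ be a $p$-adic field, and let $f_1,\ldots,f_r$ be forms over $L$ of positive degrees $d_1,\ldots,d_r$ in $N>d_1^2+\cdots+d_r^2$ variables. Then they have a common nontrivial zero in $L^N$.
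\end{conj}

By a $p$-adic field we mean a finite extension of $\QQ_p$ for some prime $p$, and we count such fields up to isomorphism. Over any field, we call a system of forms satisfying the above inequality an \emph{Artin system of type} $\bd=(d_1,\ldots,d_r)$.

Lang \cite{Lang} proved the analogous statement over $\FF_q((t))$. The conjecture itself is false, even for forms with rational coefficients. Terjanian \cite{Terjanian} found a quartic form in $18$ variables with no nontrivial zero in $\QQ_2$. Arkhipov and Karatsuba \cite{ArkhipovKaratsuba} gave counterexamples over every $\QQ_p$, and Alemu \cite{Alemu} over every $p$-adic field. One is therefore led to fix the degrees and to ask in which fields a zero can fail to exist. The basic result is the following.

\begin{thm}[Ax--Kochen \cite{AxKochen}]\label{thm:AK}
For each $\bd$ there is an integer $p_0$ such that Conjecture~\ref{conj:Artin} holds for systems of type $\bd$ over every $p$-adic field with $p>p_0$.
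\end{thm}

This is usually stated for $\QQ_p$. Its proof applies to all $p$-adic fields: an ultraproduct of such fields with residue characteristics tending to infinity is elementarily equivalent to an ultraproduct of fields $\FF_q((t))$.

Theorem~\ref{thm:AK} leaves out infinitely many fields above each small prime. The question of what can be said for a fixed prime is raised in \cite[Section 1]{KartasPerfectoid}. The closest earlier results concern extensions of infinite degree.

\begin{thm}\label{thm:known}
Let $p$ be any prime.
\begin{enumerate}
\item (Lang \cite{Lang}) The maximal unramified extension of $\QQ_p$ is $C_1$.
\item (Kartas \cite{KartasC1}) Every maximal totally ramified extension of $\QQ_p$ is $C_1$.
\item (Kartas \cite[Theorem 1.1]{KartasPerfectoid}) For each $d$ there is a finite totally ramified extension $E/\QQ_p$ such that forms of degree $d$ in more than $d^2$ variables have nontrivial zeros over every untilt of $\FF_p((t^{1/p^\infty}))$ containing $E$.
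\end{enumerate}
\end{thm}

At a finite level, these statements produce zeros in the fields that contain some particular extension of $\QQ_p$. They do not apply to $\QQ_2(2^{1/n})$ for a large prime $n$, which has residue field $\FF_2$ and no intermediate field over $\QQ_2$.

Our main result shows that, for forms over a given number field, the finite set of exceptional \emph{primes} in Theorem~\ref{thm:AK} can be replaced by a finite set of exceptional \emph{fields}.

\begin{thm}\label{thm:main}
Fix a type $\bd$ and an integer $e_0\geq1$. There is a finite set $\mcE(\bd,e_0)$ of $p$-adic fields, all primes $p$ taken together, with the following property. Let $K\subset L$ be $p$-adic fields such that $K$ has ramification index at most $e_0$ over $\QQ_p$ and $L\notin\mcE(\bd,e_0)$. Then every Artin system of type $\bd$ with coefficients in $K$ has a nontrivial zero in $L$.
\end{thm}

The set $\mcE(\bd,e_0)$ is independent of the system. The system may be singular, and $L$ may be tamely or wildly ramified. There are two limitations. The proof does not compute $\mcE(\bd,e_0)$. It also uses the bound on the ramification of the coefficient field, so we do not prove Conjecture~\ref{conj:Artin} for systems with arbitrary coefficients in a highly ramified $L$.

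The uniformity in Theorem~\ref{thm:main} has a global consequence.

\begin{cor}\label{cor:cyclotomic}
Let $F$ be a number field. There is an integer $n_0$, depending only on $\bd$ and $[F:\QQ]$, such that for all $n\geq n_0$ every Artin system of type $\bd$ over $F$ has a nontrivial zero in every completion of $F(\mu_n)$. For $\bd=(d)$ with $d\geq3$ and for such $n$, every nonsingular form of degree $d$ over $F$ in more than $(d-1)2^d$ variables has a nontrivial zero in $F(\mu_n)$.
\end{cor}

\begin{rem}
The number of variables in Theorem~\ref{thm:main} is optimal. The reduced norm of a central division algebra of index $d$ over $\QQ_p$ has $d^2$ variables, and it remains anisotropic over every extension of degree prime to $d$.

Applying the theorem to one system at a time gives two weaker statements. Every infinite algebraic extension of $\QQ_p$ is $C_2$, and the zero locus of an Artin system over a $p$-adic field has a zero-cycle of degree one. Compare \cite[Section 1]{KartasPerfectoid} and \cite{KatoKuzumaki}.
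\end{rem}

Lang's proof over $\FF_q((t))$ applies the Chevalley--Warning theorem to the digits of the unknowns. In mixed characteristic the carries raise the degrees of the resulting equations, and this argument breaks down. We show that Lang's numerical condition is again sufficient once the digits are allowed to lie in $\FF_q((t))$. We write $W$ and $W_m$ for Witt vectors and their truncations; see Section~\ref{sec:Witt}.

\begin{thm}\label{thm:CW}
Let $k$ be a finite field, and let $f_1,\ldots,f_r\in W(k)[X_1,\ldots,X_N]$ be forms of positive degrees $d_1,\ldots,d_r$. Let $a,m_1,\ldots,m_r$ be positive integers with
\begin{equation}\label{eq:numerical}
d_1m_1+\cdots+d_rm_r<Na.
\end{equation}
Then there is $x\in W(k((t)))^N$ whose image in $W_a(k((t)))^N$ is nonzero, and such that the image of $f_i(x)$ in $W_{m_i}(k((t)))$ is zero for every $i$.
\end{thm}

Here $k((t))$ cannot be replaced by $k$: Terjanian's example is built from a quartic form in nine variables with no primitive zero modulo $4$.

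We prove Theorem~\ref{thm:CW} in Section~\ref{sec:lines}. The left side of \eqref{eq:numerical} counts the equations for a line through a given solution, and the degrees of these equations play no part. In Section~\ref{sec:large} we transfer the resulting zero to $p$-adic fields of large degree. In the ramified case this amounts to substituting a uniformizer for $t$. Theorem~\ref{thm:main} and Corollary~\ref{cor:cyclotomic} are proved at the end of that section.

\medskip
\textbf{Attribution.} The use of lines on varieties of low degree goes back to Roitman \cite{Roitman}. Bloch, Esnault and Levine \cite{BEL} gave a geometric proof of the divisibility of Frobenius eigenvalues for singular hypersurfaces of low degree. Deducing congruences from Deligne's integrality theorem is a method found in the work of Esnault \cite{Esnault} and of Fakhruddin and Rajan \cite{FakhruddinRajan}. Kartas \cite{KartasC1} uses such congruences to obtain points over valued fields with finite residue field. The coarsening of valuations on ultraproducts in Section~\ref{sec:large} is a standard device from the model theory of valued fields.

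\section{Preliminaries}

A \emph{variety} is a separated scheme of finite type over a field.

\subsection{Witt vectors}\label{sec:Witt}
We refer to \cite[Chapter II, \S\S5--6]{Serre}. The ring $W_m(R)$ is the set $R^m$ with operations given by universal polynomials. Thus $W_m$ is a ring scheme whose underlying scheme is $\AAA^m$. With $[\sigma]=(\sigma,0,\ldots,0)$, we have
\begin{align}
[\sigma]\cdot(x_0,x_1,\ldots,x_{m-1})&=(\sigma x_0,\sigma^px_1,\ldots,\sigma^{p^{m-1}}x_{m-1}),\label{eq:scaling}\\
(x_0,\ldots,x_{m-1})+(0,\ldots,0,z)&=(x_0,\ldots,x_{m-2},x_{m-1}+z).\label{eq:last}
\end{align}
For any ring $A$, the last ghost component induces a ring homomorphism
\begin{equation}\label{eq:ghost}
\theta:W_m(A/p)\longrightarrow A/p^m,\qquad
(x_0,\ldots,x_{m-1})\longmapsto\sum_{b=0}^{m-1}p^b\,\tilde x_b^{\,p^{m-1-b}},
\end{equation}
where the $\tilde x_b\in A$ are arbitrary lifts.

If $k$ is a perfect field of characteristic $p$, then $W_m(k)=W(k)/p^m$. If moreover $A$ is a $W(k)$-algebra, the restriction of $\theta$ to $W_m(k)$ is the structure map composed with the $(m-1)$-st power of the Frobenius automorphism. This follows from the expansion $x=\sum_b p^b[x_b^{p^{-b}}]$.

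\subsection{Traces of Frobenius and rational points}
Let $k=\FF_q$, and fix a prime $\ell\nmid q$. All complexes on a $k$-variety belong to $D^b_c(-,\Ql)$. Cohomology groups are taken after base change to $\bar k$ unless stated otherwise. We use the base change theorems, the K\"unneth formula and the trace formula as in \cite{SGA4half}. For a complex $\mcK$ on $S$ and $s\in S(k)$, let $\operatorname{tr}_s(\mcK)$ be the alternating trace of the geometric Frobenius on the stalk at $s$.

\begin{defn}
A complex is \emph{integral} if at every closed point the eigenvalues of the geometric Frobenius on the cohomology of its stalk are algebraic integers.
\end{defn}

In particular, if the Tate twist $\mcK(1)$ is integral, then $\operatorname{tr}_s(\mcK)/q$ is an algebraic integer.

\begin{lem}[Deligne]\label{lem:integral}
Let $g:U\to S$ be a morphism of $k$-varieties. Then $Rg_!$ preserves integral complexes, and $Rg_*\Ql$ is integral.
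\end{lem}
\begin{proof}
The first assertion is \cite[Th\'eor\`eme 5.2.2]{DeligneIntegrality}. We recall how the second follows from it. Embed $U$ as an open subset of a variety $\bar U$ proper over $S$. By \cite[Theorem 4.1]{deJong}, there is a proper hypercovering $\bar U_\bullet\to\bar U$ with smooth terms such that, on each connected component, the inverse image of $\bar U\setminus U$ is a normal crossings divisor or the whole component. Let $j_b:U_b\hookrightarrow\bar U_b$ be the inverse image of $U$. The Frobenius eigenvalues on the stalks of $Rj_{b*}\Ql$ are roots of unity times nonnegative powers of $q$. Since $\bar U_b\to S$ is proper, the direct image of $\Ql$ under $g_b:U_b\to S$ is integral. Cohomological descent gives a spectral sequence $R^cg_{b*}\Ql\Rightarrow R^{b+c}g_*\Ql$, which proves the assertion.
\end{proof}

\begin{lem}\label{lem:points}
Let $g:U\to S$ be a morphism of $k$-varieties, and assume $U(k((t)))=\emptyset$. Then $\operatorname{tr}_s(Rg_*\mcK)=0$ for every complex $\mcK$ on $U$ and every $s\in S(k)$.
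\end{lem}
\begin{proof}
We use noetherian induction on $U$, and may assume that $U$ is reduced and nonempty. Let $Z\subset U$ be an integral open subset. We claim that some projective model of $k(Z)$ has no $k$-point.

Suppose otherwise. The projective models form a cofiltered system, and their sets of $k$-points are finite and nonempty. We can therefore choose a compatible system of $k$-points. The union of their local rings is a valuation ring of $k(Z)$ with residue field $k$. By inseparable local uniformization \cite[Theorem 1.3.2]{Temkin}, some finite purely inseparable extension of $k(Z)$ has a model $Z'$ on which the extended valuation is centered at a smooth point. As $k$ is perfect, the extended valuation still has residue field $k$, so its center is a smooth $k$-point. Hence $Z'(k((t)))$ is Zariski dense in $Z'$. A dense open subset of $Z'$ maps to $U$, which contradicts the hypothesis.

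After shrinking $Z$, we may thus embed it as an open subset of a projective variety $\bar Z$ with $\bar Z(k)=\emptyset$. Let $j:Z\hookrightarrow U$ be the inclusion, let $i$ be the inclusion of its complement, and consider the triangle
\[
Rg_*i_*Ri^!\mcK\longrightarrow Rg_*\mcK\longrightarrow R(gj)_*j^*\mcK.
\]
The first term has trace zero at $s$ by induction. The morphism $gj$ factors through the proper projection $\bar Z\times S\to S$. By proper base change and the trace formula, the trace of the third term at $s$ is a sum indexed by $\bar Z(k)$. It is therefore zero as well.
\end{proof}

The next statement is a form of the usual contraction lemma.

\begin{lem}\label{lem:contraction}
Let the multiplicative monoid $\AAA^1$ act on $k$-varieties $Q$ and $S$, in such a way that $0$ contracts each of them to a $k$-point. Denote this point of $S$ by $o$. If $g:Q\to S$ is equivariant, then the stalk of $Rg_*\Ql$ at $o$ is $\Ql$, placed in degree zero.
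\end{lem}
\begin{proof}
Put $\mcF=Rg_*\Ql$. Homotopy invariance gives $R\Gamma(S,\mcF)=R\Gamma(Q,\Ql)=\Ql$. Let $\mcF'$ be the extension by zero of $\mcF|_{S\setminus\{o\}}$. It suffices to prove that $R\Gamma(S,\mcF')=0$.

Let $\mu:\AAA^1\times S\to S$ be the action and let $j:\GG_m\hookrightarrow\AAA^1$ be the inclusion. By smooth base change, $\mu^*\mcF'$ and $\operatorname{pr}_S^*\mcF'$ are isomorphic over $\GG_m\times S$. The first complex vanishes on $\{0\}\times S$, so $\mu^*\mcF'\simeq j_!\Ql\boxtimes\mcF'$. Since $R\Gamma(\AAA^1,j_!\Ql)=0$, the K\"unneth formula shows that $\mu^*\mcF'$ has no cohomology. But $\mu$ has a section, so $\mu^*$ is injective on cohomology.
\end{proof}

\subsection{Valued fields}\label{sec:valued}
We use three standard facts.
\begin{enumerate}
\item[(V1)] A finite system of polynomial equations over a complete discrete valuation ring has a solution if it has one modulo every power of the maximal ideal \cite{Greenberg}.
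\item[(V2)] In a henselian valued field of residue characteristic zero, every subfield of the valuation ring is contained in a subfield that maps isomorphically onto the residue field. This follows from the lemmas of Hensel and Zorn.
\item[(V3)] An extension of henselian valued fields of residue characteristic zero, with the same residue field and the same value group, is elementary. This is a case of the Ax--Kochen--Ershov theorem; see \cite{vandenDries}.
\end{enumerate}

\begin{defn}
Let $F$ and $L$ be extensions of a field $K$. We write $F\leq_KL$ if every $K$-variety with an $F$-point has an $L$-point.
\end{defn}

The following two lemmas lift this relation from residue fields to valued fields.

\begin{lem}\label{lem:mixed}
Let $K$ be a complete discretely valued field of characteristic zero, with uniformizer $\pi$ and perfect residue field $k$ of characteristic $p$. Let $F$ be a complete discretely valued extension with uniformizer $\pi$ and perfect residue field $\kappa$. Let $L$ be an extension of $K$ with a henselian real valuation extending that of $K$, and with residue field $\lambda$. If $\kappa\leq_k\lambda$, then $F\leq_KL$.
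\end{lem}
\begin{proof}
Normalize all valuations by $v(p)=1$. Let $Y$ be an affine $K$-variety and let $y\in Y(F)$. Write the field generated by the coordinates of $y$ as $K(z,w)$, where $z=(z_1,\ldots,z_s)$ is a transcendence basis and $z_1,\ldots,z_s,w\in\OO_F$. Choose $G\in\OO_K[Z,T]$, irreducible over $K$, with $G(z,w)=0$. There is a nonzero $H\in\OO_K[Z]$ such that the variety $\{G=0,\ H\neq0\}$ maps to $Y$. Write
\[
\frac{\partial G}{\partial T}(z,w)=\pi^{b_1}u_1,\qquad H(z)=\pi^{b_2}u_2,\qquad u_1,u_2\in\OO_F^\times,
\]
and choose an integer $m$ greater than $2v(\pi^{b_1})$ and $v(\pi^{b_2})$.

The ring $\OO_K$ is finite and free over $W(k)$, and $\OO_F/p^m=\OO_K\otimes_{W(k)}W_m(\kappa)$. Choose a finitely generated $k$-subalgebra $A\subset\kappa$ such that the subring $\OO_K\otimes_{W(k)}W_m(A)$ contains the classes of the $z_i$, of $w$, and of $u_1^{\pm1},u_2^{\pm1}$. After localizing, we may assume that $A$ is smooth over $k$. Then $A'=A^{1/p^{m-1}}\subset\kappa$ is also a smooth $k$-algebra.

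By hypothesis there is a $k$-homomorphism $A'\to\lambda$. The kernel of $\OO_L/p\to\lambda$ is a filtered union of nilpotent ideals, so smoothness lifts this map to a $k$-homomorphism $A'\to\OO_L/p$. Consider the composite
\[
W_m(A)\longrightarrow W_m(A')\longrightarrow W_m(\OO_L/p)\xrightarrow{\ \theta\ }\OO_L/p^m,
\]
where the first arrow extracts $p^{m-1}$-th roots of the components and the last is \eqref{eq:ghost}. The two Frobenius twists cancel, so the composite is $W(k)$-linear. It extends to an $\OO_K$-algebra homomorphism
\[
\OO_K\otimes_{W(k)}W_m(A)\longrightarrow\OO_L/p^m.
\]
Lift the images of $z,w$ to $z',w'$ over $\OO_L$. Since $u_1$ and $u_2$ map to units, we have
\[
v(G(z',w'))\geq m>2v\Bigl(\frac{\partial G}{\partial T}(z',w')\Bigr),\qquad H(z')\neq0.
\]
By Hensel's lemma $G(z',T)$ has a root in $L$. This gives an $L$-point of $Y$.
\end{proof}

\begin{lem}\label{lem:equal}
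Let $K$ be a henselian valued field whose residue field $K_1$ has characteristic zero. Let $F,L$ be henselian valued extensions with residue fields $F_1,L_1$, and assume that $F$ has the same value group as $K$. If $F_1\leq_{K_1}L_1$, then $F\leq_KL$.
\end{lem}
\begin{proof}
Every finitely generated $K_1$-subalgebra of $F_1$ admits a $K_1$-homomorphism to $L_1$. Hence $F_1$ embeds over $K_1$ in an ultrapower of $L_1$. Replacing $L$ by the corresponding ultrapower does not change which $K$-varieties have $L$-points, so we may assume $F_1\subset L_1$.

By (V2), lift $K_1$ to a subfield of $K$, and extend this to lifts of $F_1$ in $F$ and of $L_1$ in $L$. If $b_i\in F_1$ are linearly independent over $K_1$ and $a_i\in K$, then $v(\sum a_ib_i)=\min v(a_i)$, both in $F$ and in $L$. Thus the two composita $KF_1\subset F$ and $KF_1\subset L$ are isomorphic as valued fields over $K$. The henselization $F'\subset F$ of the first therefore embeds in $L$ over $K$. It has the same residue field and value group as $F$. By (V3), a $K$-variety with an $F$-point has an $F'$-point, and hence an $L$-point.
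\end{proof}

\section{Lines and zeros in Witt vectors}\label{sec:lines}

In this section we keep the notation and hypotheses of Theorem~\ref{thm:CW}. Put
\[
q=|k|,\qquad m=\max(a,m_1,\ldots,m_r),\qquad n=Na.
\]
All schemes are over $k$. Let $Q\subset W_m^N$ be the closed subscheme on which $f_i(x)$ has image zero in $W_{m_i}$ for every $i$. Let $S=W_a^N$, which we identify with $\AAA^n$ by means of the Witt components. Truncation defines a morphism $g:Q\to S$, and we set
\[
\mcF=Rg_*\Ql.
\]
We shall study $R\Gamma_c(S,\mcF)$. Thus supports are compact in the first $a$ digits and unrestricted in the others.

\subsection{Analysis of lines}
For a point $y=(y_{\alpha,b})$ of $\AAA^n$, with $1\leq\alpha\leq N$ and $0\leq b<a$, define $\tilde y\in W_m^N$ by
\[
\tilde y_\alpha=\bigl(y_{\alpha,0},\,y_{\alpha,1}^{p},\,\ldots,\,y_{\alpha,a-1}^{p^{a-1}},\,0,\ldots,0\bigr).
\]
By \eqref{eq:scaling}, multiplying $y$ by a scalar $\sigma$ multiplies $\tilde y$ by $[\sigma]$. Expand
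\[
f_i(X+TY)=\sum_{j=0}^{d_i}T^jf_{ij}(X,Y),
\]
so that $f_{ij}$ has degree $j$ in $Y$. Let $\varphi_{ijb}(x,y)$ be the Witt component of index $b$ of $f_{ij}(x,\tilde y)$. By \eqref{eq:scaling}, this polynomial is homogeneous of degree $jp^b$ in $y$.

Put $P=\PP^{n-1}$, and let $\iota:I\hookrightarrow Q\times P$ be the closed subscheme defined by
\begin{equation}\label{eq:lines}
\varphi_{ijb}(x,y)=0\qquad(1\leq i\leq r,\quad1\leq j\leq d_i,\quad0\leq b<m_i).
\end{equation}
The number of these equations is $\nu=\sum_id_im_i$, and \eqref{eq:numerical} says that $\nu\leq n-1$. Denote by
\[
\rho:I\longrightarrow Q,\qquad\gamma:I\longrightarrow S\times P
\]
the first projection and the restriction of $g\times\operatorname{id}$. Put $\mcG=R\gamma_*\Ql$.

\begin{lem}\label{lem:summand}
The natural map $\Ql\to R\rho_*\Ql$ on $Q$ has a retraction.
\end{lem}
\begin{proof}
In this proof cohomology is taken over $k$. Let $h=c_1(\OO_P(1))$. The polynomial $\varphi_{ijb}$ trivializes $\OO(jp^b)$ outside its zero scheme in $Q\times P$. It therefore defines a class in $H^2(-,\Ql(1))$ with support in that zero scheme, lifting $jp^bh$. Multiplying the $\nu$ classes attached to \eqref{eq:lines} with $h^{n-1-\nu}$ gives an element of
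\[
H^{2n-2}_I\bigl(Q\times P,\Ql(n-1)\bigr)=\operatorname{Hom}\bigl(\iota_*\Ql,\Ql(n-1)[2n-2]\bigr).
\]
After forgetting supports, this element is $Dh^{n-1}$, where $D$ is the product of the positive integers $jp^b$.

Push the corresponding morphism forward to $Q$, and compose with the trace map of the projective bundle $Q\times P\to Q$. We obtain a morphism $R\rho_*\Ql\to\Ql$. Its composite with the natural map is multiplication by $D$, since $h^{n-1}$ has trace one. Dividing by $D$ gives the retraction.
\end{proof}

No assumption on the dimension or the singularities of $I$ was needed in this argument.

\begin{lem}\label{lem:constant}
Let $k'/k$ be a finite extension and let $y\in P(k')$. There is a nonzero vector $z\in\AAA^n(k')$ with the following property. For every finite extension $k''/k'$ and every $s\in S(k'')$, let $C\subset S_{k''}=\AAA^n_{k''}$ be the affine line through $s$ with direction $z$. Then the restriction of $\mcG$ to $C\times\{y\}$ is the pullback from $\operatorname{Spec}k''$ of its stalk at $(s,y)$.
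\end{lem}
\begin{proof}
Let $\hat P=\AAA^n\setminus\{0\}$, and let $\hat\gamma:\hat I\to S\times\hat P$ be the base change of $\gamma$. By smooth base change, $\hat{\mcG}=R\hat\gamma_*\Ql$ is the pullback of $\mcG$.

For a $k$-algebra $R$, a point $(x,y)$ of $W_m^N\times\hat P$ with values in $R$ lies in $\hat I$ exactly when $f_i(x+T\tilde y)$ is zero in $W_{m_i}(R)[T]$ for every $i$. This condition is preserved by the substitution $T\mapsto T+u$. Thus the additive group of $W_m$ acts on $\hat I$ by
\[
u\cdot(x,y)=(x+u\tilde y,\,y).
\]
The truncation of this formula defines an action on $S\times\hat P$ for which $\hat\gamma$ is equivariant. As $W_m$ is smooth, smooth base change gives
\begin{equation}\label{eq:equivariant}
\operatorname{act}^*\hat{\mcG}\simeq\operatorname{pr}^*\hat{\mcG}\qquad\text{on }W_m\times S\times\hat P.
\end{equation}

Choose a representative $y\in\hat P(k')$ of the given point. The image $\bar y$ of $\tilde y$ in $W_a(k')^N$ is nonzero. Let $b\geq0$ be maximal with $p^b\bar y\neq0$, and put $z=p^b\bar y$. Since $pz=0$ and $k'$ is a field, only the last Witt components of $z$ can be nonzero. By \eqref{eq:scaling} and \eqref{eq:last},
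\[
([\sigma]p^b)\cdot(s,y)=(s+\sigma^{p^{a-1}}z,\,y),
\]
where the operations on the right are those of the vector space $\AAA^n$.

Restrict \eqref{eq:equivariant} to the curve $\sigma\mapsto([\sigma]p^b,s,y)$. We find that $\mcG|_{C\times\{y\}}$ becomes the asserted constant complex after pullback along the map $\AAA^1\to C$, $\sigma\mapsto s+\sigma^{p^{a-1}}z$. This map is a universal homeomorphism, so the lemma follows.
\end{proof}

\subsection{Analysis of Frobenius eigenvalues}

\begin{prop}\label{prop:divisible}
The complex $R\Gamma_c(S,\mcF)(1)$ is integral.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:summand}, $\mcF$ is a direct summand of $R(g\rho)_*\Ql=R\operatorname{pr}_{S*}\mcG$. The projection $\operatorname{pr}_S:S\times P\to S$ is proper. Hence $R\Gamma_c(S,\mcF)$ is a direct summand of
\[
R\Gamma_c(S\times P,\mcG)=R\Gamma_c(P,R\operatorname{pr}_{P!}\mcG).
\]
By Lemma~\ref{lem:integral}, it is enough to prove that $R\operatorname{pr}_{P!}\mcG(1)$ is integral.

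Let $y$ be a closed point of $P$ with residue field $k'$, and let $\mcG_y$ be the restriction of $\mcG$ to $S_{k'}=S\times\{y\}$. The stalk to be examined is $R\Gamma_c(S_{k'},\mcG_y)(1)$. Choose $z$ as in Lemma~\ref{lem:constant}, and let $\psi:S_{k'}\to\AAA^{n-1}_{k'}$ be a linear surjection with kernel spanned by $z$. If $w$ is a closed point of the target with residue field $k''$, its fiber is an affine line over $k''$ with direction $z$. Choose a $k''$-point $s$ on it. Lemma~\ref{lem:constant} gives
\begin{equation}\label{eq:twist}
(R\psi_!\mcG_y)_w\simeq\mcG_{(s,y)}(-1)[-2].
\end{equation}
The complex $\mcG$ is integral by Lemma~\ref{lem:integral}. So \eqref{eq:twist} shows that $R\psi_!\mcG_y(1)$ is integral. One more application of Lemma~\ref{lem:integral} shows that $R\Gamma_c(S_{k'},\mcG_y)(1)$ is integral.
\end{proof}

\subsection{Proof of the Witt vector theorem}

\begin{proof}[Proof of Theorem~\ref{thm:CW}]
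By the trace formula and Proposition~\ref{prop:divisible}, the number
\begin{equation}\label{eq:sum}
\frac1q\sum_{s\in S(k)}\operatorname{tr}_s(\mcF)
\end{equation}
is an algebraic integer. The $f_i$ are homogeneous of positive degree, so multiplication by $[\sigma]$ defines compatible actions of the monoid $\AAA^1$ on $Q$ and on $S$. They contract both schemes to the origin. Lemma~\ref{lem:contraction} gives $\operatorname{tr}_0(\mcF)=1$.

Since $1/q$ is not an algebraic integer, some $s\neq0$ contributes a nonzero term to \eqref{eq:sum}. Put $U=g^{-1}(S\setminus\{0\})$. Lemma~\ref{lem:points}, applied to $U\to S\setminus\{0\}$ and the constant sheaf, shows that $U$ has a $k((t))$-point. Any lift of this point to $W(k((t)))^N$ has the required properties.
\end{proof}

\section{Fields of large degree}\label{sec:large}

Valuations in this section are normalized by $v(p)=1$. For a $p$-adic field $K$ with residue field $k$, let $\kappa$ be the perfect closure of $k((t))$, and put
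\[
\tilde K=K\otimes_{W(k)}W(\kappa).
\]
This is a complete discretely valued field with residue field $\kappa$, and a uniformizer of $K$ is a uniformizer of $\tilde K$.

\begin{prop}\label{prop:tilde}
Every Artin system over $K$ has a nontrivial zero in $\tilde K$.
\end{prop}
\begin{proof}
We may assume that the coefficients lie in $\OO_K$. Let $e$ be the rank of $\OO_K$ over $W(k)$. Expanding the variables and the equations in a basis turns each $f_i$ into $e$ forms of degree $d_i$ in $eN$ variables over $W(k)$.

Fix an integer $c\geq1$, choose $a>c\sum_id_i$, and put $m_i=d_ia+c$. Since $N>\sum_id_i^2$, we have
\[
e\sum_id_im_i=e\Bigl(a\sum_id_i^2+c\sum_id_i\Bigr)<eNa.
\]
Theorem~\ref{thm:CW} and the inclusion $W(k((t)))\subset W(\kappa)$ therefore give $x\in\OO_{\tilde K}^N$ with
\[
\min_\alpha v(x_\alpha)<a,\qquad v(f_i(x))\geq d_ia+c.
\]
Dividing $x$ by a coordinate of least valuation, we get a solution modulo $p^c$ in $\OO_{\tilde K}^N$ with one coordinate equal to $1$. The same coordinate occurs for infinitely many $c$. We set it equal to $1$ and conclude by (V1).
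\end{proof}

To pass from $\tilde K$ to finite extensions of $K$, uniformly in the system, we use the following construction.

\begin{constr}\label{construction}
Fix a prime $p$ and an integer $e\geq1$. Let $K_j\subset L_j$, for $j\geq1$, be finite extensions of $\QQ_p$ such that each $K_j$ has ramification index $e$ and $[L_j:\QQ_p]\to\infty$. Choose a nonprincipal ultrafilter on the indices, and let
\[
K^*,\qquad F^*,\qquad L^*
\]
be the ultraproducts of the fields $K_j$, $\tilde K_j$ and $L_j$. They carry henselian valuations $v$ with values in an ultrapower of $\RR$.

In each of these fields, the elements whose valuation is bounded below by a real number form a valuation ring. We call the associated valuation \emph{coarse}. It is henselian, and its residue field has characteristic zero because $p$ is a coarse unit. Denote the three residue fields by $K_1,F_1,L_1$. The fields $K^*$ and $F^*$ have the same value group for $v$, hence also for the coarse valuation.

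The standard part of $v$ induces real valuations on $K_1,F_1,L_1$. These are henselian, since henselianity passes to coarsenings and to the valuations induced on their residue fields. Denote their residue fields by $k_1,\kappa_1,\lambda$. Both $K_1$ and $F_1$ have value group $\frac1e\ZZ$, and both are complete by the countable saturation of ultraproducts. The fields $k_1$ and $\kappa_1$ are the ultraproducts of the residue fields of the $K_j$ and of the $\tilde K_j$. In particular they are perfect.
\end{constr}

\begin{lem}\label{lem:residue}
In Construction~\ref{construction}, we have $\kappa_1\leq_{k_1}\lambda$.
\end{lem}
\begin{proof}
Let $V$ be a $k_1$-variety with a $\kappa_1$-point, and let $Z\subset V$ be the reduced closure of the image of this point. A finite field $k$ is algebraically closed in the perfect closure of $k((t))$. By \L o\'s's theorem, $k_1$ is algebraically closed in $\kappa_1$. Since $k_1$ is perfect, $Z$ is geometrically integral.

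Let $l_j$ be the residue field of $L_j$, and let $l^*$ be the ultraproduct of the $l_j$. The Teichm\"uller representatives give ring homomorphisms $l_j\to\OO_{L_j}/p$. The ultraproduct of the rings $\OO_{L_j}/p$ maps onto $\lambda$, so we obtain an embedding $l^*\subset\lambda$ over $k_1$. If $l^*$ is infinite, the Lang--Weil estimates show that every geometrically integral $l^*$-variety has a rational point. Thus $Z(\lambda)\neq\emptyset$ in this case.

Suppose now that $l^*$ is finite. Then $k_1$ is a finite field $k$, which we identify with the residue field of $K_j$ for almost all $j$ in the sense of the ultrafilter. The field $\kappa_1$ is an ultrapower of the perfect closure of $k((t))$. Hence $V$ has a point over $k((t^{1/p^b}))$ for some $b$. This field is $k$-isomorphic to $k((t))$, so $V(k((t)))\neq\emptyset$.

It remains to embed $k((t))$ in $\lambda$. The degrees of the $L_j$ tend to infinity, while their residue fields are bounded along the ultrafilter. Uniformizers $\pi_j$ of $L_j$ therefore satisfy $v(\pi_j)\to0$ along the ultrafilter. The $k$-homomorphisms
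\[
k[[t]]\longrightarrow\OO_{L_j}/p,\qquad t\longmapsto\pi_j,
\]
are well defined because $\pi_j$ is nilpotent modulo $p$. They induce a $k$-homomorphism $k[[t]]\to\lambda$. The image of $t$ is nonzero, since the valuation of $(\pi_j)_j$ has standard part zero. The homomorphism thus extends to $k((t))$.
\end{proof}

\begin{prop}\label{prop:transfer}
In Construction~\ref{construction}, we have $F^*\leq_{K^*}L^*$.
\end{prop}
\begin{proof}
Lemmas~\ref{lem:residue} and~\ref{lem:mixed} give $F_1\leq_{K_1}L_1$. Now apply Lemma~\ref{lem:equal} to the coarse valuations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By setting variables equal to zero, we may restrict to systems in exactly $N=1+\sum_id_i^2$ variables. Suppose that the theorem fails. Then there are pairwise nonisomorphic $p$-adic fields $L_j$, subfields $K_j\subset L_j$ of ramification index at most $e_0$, and Artin systems of type $\bd$ over $K_j$ with no nontrivial zero in $L_j$.

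By Theorem~\ref{thm:AK}, only finitely many residue characteristics occur. After passing to a subsequence, we may assume that the prime $p$ and the ramification index of $K_j$ are constant. The field $\QQ_p$ has finitely many extensions of each degree, so $[L_j:\QQ_p]\to\infty$. We are in the situation of Construction~\ref{construction}.

The ultraproduct of the given systems defines a closed subscheme $X\subset\PP^{N-1}_{K^*}$. Proposition~\ref{prop:tilde} and \L o\'s's theorem give $X(F^*)\neq\emptyset$. By Proposition~\ref{prop:transfer}, $X(L^*)\neq\emptyset$. A second application of \L o\'s's theorem shows that the $j$-th system has a nontrivial zero in $L_j$ for some $j$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cyclotomic}]
Take $e_0=[F:\QQ]$. Each field in the finite set $\mcE(\bd,e_0)$ contains finitely many roots of unity. Choose $n_0\geq3$ greater than all their orders, and let $n\geq n_0$.

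A nonarchimedean completion $L$ of $F(\mu_n)$ does not belong to $\mcE(\bd,e_0)$, and the closure of $F$ in $L$ has ramification index at most $e_0$. So Theorem~\ref{thm:main} supplies a nontrivial zero in $L$. Every archimedean completion is $\CC$, where a nontrivial zero exists because $N>r$. This proves the first assertion.

Over any number field, a nonsingular form of degree $d$ in more than $(d-1)2^d$ variables satisfies the Hasse principle \cite{Skinner,FreiMadritsch}. Since $(d-1)2^d\geq d^2$, the second assertion follows from the first.
\end{proof}

\end{document}
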